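\documentclass[11pt,a4paper]{amsart}
\usepackage{geometry,amssymb,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem*{convention}{Convention}
\theoremstyle{remark}
\newtheorem{question}{Question}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\QI}{QI}
\DeclareMathOperator{\Conf}{Conf}
\newcommand{\B}{\mathbb B}
\newcommand{\PB}{\mathbb P}
\newcommand{\EB}{\widehat{\mathbb B}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\Sym}{\mathfrak S}

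\begin{document}
\title[Quasi-isometric rigidity of graph braid groups]{Product regions and quasi-isometric rigidity of graph braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq2$, we prove that the $n$-strand braid group of almost every finite graph is quasi-isometrically rigid. If the connectivity of each of two graphs is at least a constant multiple, depending on $n$, of the logarithm of its order, then every quasi-isometry between their $n$-strand braid groups is at bounded distance from a map induced by an isomorphism of the graphs. This classifies these groups up to quasi-isometry, determines all finitely generated groups quasi-isometric to them, and computes their automorphism groups and abstract commensurators. In particular, the braid group of a random graph is its own quasi-isometry group, already on two strands. The proof recovers configurations of particles by counting the maximal product regions that contain them.
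\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a connected finite graph, and let $\Conf_n(\Gamma)$ be the space of ordered $n$-tuples of distinct points of $\Gamma$. The fundamental groups of $\Conf_n(\Gamma)$ and $\Conf_n(\Gamma)/\Sym_n$ are the \emph{pure graph braid group} $\PB_n(\Gamma)$ and the \emph{graph braid group} $\B_n(\Gamma)$. Both are fundamental groups of compact special cube complexes \cite{Abr00,CW04,Gen21}. A basic problem is to decide how much these groups remember about $\Gamma$. For example, Sabalka showed how to reconstruct a tree from its braid group on four or five strands \cite{Sab09}.

The large-scale form of the problem asks for the classification of graph braid groups up to quasi-isometry. It has been studied mostly for two strands. Fernandes \cite{Fer12} introduced an invariant called the intersection complex, and used its dimension to distinguish the $2$-braid groups of complete graphs from one another. Oh \cite{Oh22,Oh26} developed this invariant for weakly special square complexes, proving that quasi-isometries preserve maximal product subcomplexes. An and Oh determined which graph braid groups are quasi-isometric to free groups \cite{AO26a}, and classified the $2$-braid groups of bunches of grapes (trees with cycles attached) and the $4$-braid groups of trees \cite{AO25,AO26b}. Different bunches of grapes often have quasi-isometric $2$-braid groups. In \cite{AO26b} they raise the question of how much of a graph the quasi-isometry type of its $2$-braid group retains.

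These classifications concern special families of graphs. Here we solve the classification problem for a class that contains almost all graphs, for every number $n\geq2$ of strands. Within this class the quasi-isometry type retains the entire graph. Moreover, we describe every individual quasi-isometry. The resulting rigidity is of the kind known for non-arithmetic non-uniform lattices acting on hyperbolic spaces of dimension at least three \cite{Sch95} and for mapping class groups \cite{BKMM12}. It contrasts with the behavior of right-angled Artin groups, where even the atomic groups have infinite index in their quasi-isometry groups \cite{BKS08}.

\begin{convention}
The graphs $\Gamma,\Gamma'$ are finite and simple and have at least two vertices. We write $\kappa(\Gamma)$ for the vertex connectivity and $\Gamma[A]$ for the subgraph induced on $A\subseteq V(\Gamma)$. For a finitely generated group $G$, we write $\Comm(G)$ for its abstract commensurator and $\QI(G)$ for its group of self-quasi-isometries modulo bounded distance.
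\end{convention}

\subsection{Main results}

Our hypothesis says that a sparse random set of vertices is very likely to be connected and dominating.

\begin{definition}[Robust graphs]\label{Def:Robust}
A set $A\subseteq V(\Gamma)$ is \emph{ample} if $\Gamma[A]$ is connected and every vertex of $\Gamma$ has at least three neighbors in $A$. For $n\geq2$, the graph $\Gamma$ is \emph{$n$-robust} if the random set containing each vertex independently with probability $n^{-2}$ is ample with probability at least $1-1/(400n^5)$.
\end{definition}

There is a constant $c_n$ such that $\Gamma$ is $n$-robust whenever
\[\kappa(\Gamma)\geq c_n\log|V(\Gamma)|;\]
see Proposition~\ref{Prop:Robust}. Large complete graphs, large balanced complete bipartite graphs and random graphs are examples.

The group $\B_n(\Gamma)$ acts geometrically on a CAT(0) cube complex $X_n(\Gamma)$, the universal cover of a discrete model of $\Conf_n(\Gamma)$. A graph isomorphism $\Gamma\to\Gamma'$ and a permutation of the particles together induce an isomorphism of the discrete models. We call its lifts $X_n(\Gamma)\to X_n(\Gamma')$ \emph{standard isomorphisms}. For robust $\Gamma$, the standard automorphisms of $X_n(\Gamma)$ form a group $\EB_n(\Gamma)$ with
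\[1\longrightarrow\B_n(\Gamma)\longrightarrow\EB_n(\Gamma)\longrightarrow\Aut(\Gamma)\longrightarrow1.\]

\begin{theorem}[Rigidity of quasi-isometries]\label{Thm:Main}
Let $n\geq2$, and let $\Gamma$ and $\Gamma'$ be $n$-robust. Every quasi-isometry $f\colon X_n(\Gamma)\to X_n(\Gamma')$ is at bounded distance from a unique standard isomorphism. The bound depends only on $n$, the two graphs and the quasi-isometry constants of $f$.
\end{theorem}

The following three consequences are proved in Section~\ref{Sec:Applications}.

\begin{corollary}[Classification]\label{Cor:Classification}
Let $n,m\geq2$, let $\Gamma$ be $n$-robust, and let $\Gamma'$ be $m$-robust. Then $\B_n(\Gamma)$ and $\B_m(\Gamma')$ are quasi-isometric if and only if $n=m$ and $\Gamma\cong\Gamma'$.
\end{corollary}

\begin{corollary}[Rigidity of the groups]\label{Cor:Groups}
Let $n\geq2$, and let $\Gamma$ be $n$-robust.
\begin{enumerate}
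\item The natural maps from $\EB_n(\Gamma)$ to $\QI(\B_n(\Gamma))$, $\Comm(\B_n(\Gamma))$, $\Aut(\B_n(\Gamma))$ and $\Aut(\PB_n(\Gamma))$ are isomorphisms. In particular,
\[\Out(\B_n(\Gamma))\cong\Aut(\Gamma),\qquad\Out(\PB_n(\Gamma))\cong\Aut(\Gamma)\times\Sym_n.\]
\item A finitely generated group is quasi-isometric to $\B_n(\Gamma)$ if and only if it admits a homomorphism to $\EB_n(\Gamma)$ with finite kernel and finite-index image.
\end{enumerate}
\end{corollary}

\begin{corollary}[Almost all graphs]\label{Cor:Random}
Fix $n\geq2$. There is a constant $C_n$ such that, for $C_n(\log N)/N\leq q\leq1/2$, the Erd\H os--R\'enyi graph $\Gamma=G(N,q)$ is $n$-robust and satisfies
\[\QI(\B_n(\Gamma))=\B_n(\Gamma)\]
with probability tending to $1$ as $N\to\infty$. The $n$-braid groups of the connected graphs on $N$ vertices fall into $(1+o(1))2^{\binom N2}/N!$ quasi-isometry classes. This is asymptotically the number of such graphs up to isomorphism.
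\end{corollary}

Some hypothesis on the graphs is needed. The groups $\B_2(K_5)$ and $\B_2(K_{3,3})$ are closed hyperbolic surface groups \cite{Abr00}. They are therefore quasi-isometric to each other and have uncountable quasi-isometry groups.

\subsection{Counting product regions}

Color the vertices of $\Gamma$ with $n$ colors, and confine the $i$-th particle to the subgraph induced on the $i$-th color class. For a robust graph, most colorings give in this way maximal products of $n$ trees in $X_n(\Gamma)$, which we call \emph{regions}. We deduce from Huang's theorem on top-dimensional flats \cite{Hua17a} that quasi-isometries preserve regions. For $n=2$ this is due to Oh \cite{Oh22}.

We then recover vertices from the way flats intersect, a strategy that comes from \cite{BKS08,Hua17b}. The difficulty is that a quasi-isometry does not visibly distinguish a bounded intersection from an empty one. We overcome it by counting. Products were already counted in \cite{Fer12}, to obtain a numerical invariant; here the count locates individual points.

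Let $N=|V(\Gamma)|$, and let $x\in X_n(\Gamma)$ be a point at which all particles sit on vertices of $\Gamma$. Almost $n^{N-n}$ regions pass through $x$, and most pairs of them share a flat. Sharing a flat is preserved by quasi-isometries, so a fractional Helly theorem provides a point $x'$ lying in most of the image regions. Since $n^{N-n}$ is also an upper bound for the number of regions through a point, the two graphs have the same order and $x'$ is unique. A similar count detects when two such points differ by moving one particle across one edge, and this is enough to reconstruct the graph.

\subsection{Further questions}

Our count uses the fact that most colorings have connected color classes. This fails for large graphs of bounded degree.

\begin{question}[Constant connectivity]
Is there a constant $k_n$ such that Theorem~\ref{Thm:Main} holds for all $k_n$-connected graphs?
\end{question}

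Corollary~\ref{Cor:Classification} requires both graphs to be robust. For an arbitrary second graph, Corollary~\ref{Cor:Groups}(2) reduces the classification to the following question, which we do not settle.

\begin{question}[Arbitrary comparison graphs]
Let $\Gamma$ be $n$-robust. If $\B_m(\Gamma')$ is isomorphic to a finite-index subgroup of $\EB_n(\Gamma)$, must $m=n$, with $\Gamma'$ homeomorphic to $\Gamma$?
\end{question}

\subsection{Outline of the paper}

Section~\ref{Sec:Prelim} fixes the cubical model and gives criteria for robustness. Section~\ref{Sec:Regions} describes the regions and proves their invariance. Section~\ref{Sec:Moves} studies the graph of one-particle moves and counts the regions through its vertices. Theorem~\ref{Thm:Main} is proved in Section~\ref{Sec:Rigidity}, and the corollaries in Section~\ref{Sec:Applications}.

\section{Preliminaries}\label{Sec:Prelim}

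\begin{convention}
Fix $n\geq2$, and write $[n]=\{1,\dots,n\}$, $V=V(\Gamma)$ and $N=|V|$. Objects associated to a second graph $\Gamma'$ carry a prime. From Subsection~\ref{Sub:Model} through Section~\ref{Sec:Rigidity}, both graphs are connected and have minimum degree at least $2n+3$. By Lemma~\ref{Lem:Sampling}, this holds for $n$-robust graphs.
\end{convention}

\subsection{Robust graphs}

A \emph{coloring} is any map $c\colon V\to[n]$. It is \emph{ample} if all its color classes are ample. Two colorings $c,c^*$ are \emph{linked} if $c^{-1}(i)\cap(c^*)^{-1}(i)$ is ample for every $i$. Supersets of ample sets are ample, so linked colorings are ample. Throughout the paper we put
\[\eta=\frac1{100n^4}.\]

\begin{lemma}[Random colorings]\label{Lem:Sampling}
Let $\Gamma$ be $n$-robust.
\begin{enumerate}
\item $\Gamma$ is connected and has minimum degree at least $2n+3$.
\item Prescribe the colors on a set $W$ of at most $n+1$ vertices. Two independent uniformly random colorings with these prescribed values are linked with probability at least $1-\eta$. In particular, one such coloring is ample with probability at least $1-\eta$.
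\end{enumerate}
\end{lemma}
\begin{proof}
Let $A$ be the random set of Definition~\ref{Def:Robust}. A graph with an ample set is connected. If some vertex had at most $2n^2$ neighbors, then $A$ would miss all of them with probability at least $(1-n^{-2})^{2n^2}\geq1/16$. Since $2n^2\geq2n+3$, this proves (1).

The set $A$ misses $W$ with probability at least $1-(n+1)/n^2\geq1/4$. Conditioned on this event, $A$ has the same distribution as $(c^{-1}(i)\cap(c^*)^{-1}(i))\setminus W$. The latter set therefore fails to be ample with probability at most $4/(400n^5)$. Summing over $i$ gives (2).
\end{proof}

We use the following consequence of the vertex sampling theorem of Censor-Hillel, Ghaffari, Giakkoupis, Haeupler and Kuhn.

\begin{theorem}[Vertex sampling, \cite{CGGHK17}]\label{Thm:Sampling}
There is a constant $\beta$ with the following property. Keep each vertex of a $k$-connected graph on $N$ vertices independently with probability $q\geq\beta\sqrt{(\log N)/k}$. Then the kept vertices induce a connected subgraph with probability tending to $1$ as $N\to\infty$, uniformly in the graph.
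\end{theorem}

\begin{proposition}[Logarithmic connectivity suffices]\label{Prop:Robust}
There is a constant $c_n$ such that every graph with $\kappa(\Gamma)\geq c_n\log N$ is $n$-robust.
\end{proposition}
\begin{proof}
Put $k=\kappa(\Gamma)$. Since $N>k\geq c_n\log2$, we can force $N$ and $k$ to be large by taking $c_n$ large. If $c_n\geq\beta^2n^4$, then Theorem~\ref{Thm:Sampling} applies with $q=n^{-2}$. Every vertex has degree at least $k$. By Chernoff's inequality, the probability that some vertex has fewer than three sampled neighbors is at most $N\exp(-k/(8n^2))$. For large $c_n$, the two failure probabilities sum to less than $1/(400n^5)$.
\end{proof}

\begin{example}[Dense graphs]\label{Ex:Dense}
A set containing three common neighbors of every pair of vertices is ample. Hence, by Chernoff's inequality alone, a sufficiently large graph in which any two vertices have at least $N/5$ common neighbors is $n$-robust. This already covers almost all graphs on $N$ vertices.
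\end{example}

\subsection{Graph braid groups}\label{Sub:Model}

Subdivide each edge of $\Gamma$ into $n+1$ edges. Let $D\subseteq\Gamma^n$ be the union of all products of $n$ pairwise disjoint closed cells of the subdivision. We reserve the terms \emph{vertex of $\Gamma$} and \emph{edge of $\Gamma$} for the original cells.

\begin{theorem}[The cubical model, \cite{Abr00,CW04,Gen21}]
The space $D$ is a compact connected nonpositively curved special cube complex of dimension $n$. The spaces $D$ and $D/\Sym_n$ are deformation retracts of $\Conf_n(\Gamma)$ and $\Conf_n(\Gamma)/\Sym_n$, respectively.
\end{theorem}

Let $X=X_n(\Gamma)$ be the universal cover of $D$, with covering map
\[p=(p_1,\dots,p_n)\colon X\longrightarrow D\subseteq\Gamma^n.\]
The group $\Aut(\Gamma)\times\Sym_n$ acts on $D$, and it acts faithfully on $D\cap V^n$. The lifts of its elements to $X$ form the group $\EB_n(\Gamma)$, which acts properly and cocompactly. The lifts of the identity form the normal subgroup $\PB_n(\Gamma)$, and the lifts of elements of $\Sym_n$ form the normal subgroup $\B_n(\Gamma)$.

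\subsection{Trees and flats}

Each edge of $X$ moves one particle, which we call its \emph{type}. Opposite edges of a square have the same type, and adjacent edges of a square have different types. Thus every hyperplane has a type, and hyperplanes of the same type are disjoint. Let $\cT_i$ be the tree dual to the hyperplanes of type $i$. Since combinatorial distance counts separating hyperplanes, the cubical map
\[X\longrightarrow\cT_1\times\dots\times\cT_n\]
is an isometric embedding for the $\ell^1$-metrics. We use these metrics and identify $X$ with its image.

A \emph{flat} is a subset of $X$ that is isometric to Euclidean $n$-space in the CAT(0) metric. As $\dim X=n$, a flat is a subcomplex isomorphic to the standard cubulation of $\mathbb R^n$. The $n$ directions of each of its cubes have distinct types, and adjacent cubes share $n-1$ directions, so each coordinate direction has a constant type. It follows that the flats are exactly the products $F=\ell_1\times\dots\times\ell_n$ of lines $\ell_i\subseteq\cT_i$ that are contained in $X$. In particular, two flats at finite Hausdorff distance are equal.

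\begin{theorem}[Invariance of flats, {\cite[Theorem~1.3]{Hua17a}}]\label{Thm:Huang}
Let $f$ be a quasi-isometry between the universal covers of two compact nonpositively curved special cube complexes of dimension $n$. There is a constant $C$, depending only on the complexes and the quasi-isometry constants, such that the image of every $n$-dimensional flat is at Hausdorff distance at most $C$ from an $n$-dimensional flat.
\end{theorem}

Huang states this for weakly special complexes. As he notes, these include all compact special complexes up to finite covers. A quasi-isometry $f\colon X\to X'$ therefore induces a bijection $f_*$ between the sets of flats. Its inverse is induced by any quasi-inverse $\bar f$.

\section{Product regions}\label{Sec:Regions}

In this section we identify the maximal products of branching trees in $X$ and show that quasi-isometries preserve them. Robustness is not needed here.

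\subsection{Regions and colorings}

\begin{definition}[Regions]
A \emph{branching product} is a subset $S_1\times\dots\times S_n\subseteq X$, where each $S_i\subseteq\cT_i$ is a subtree with no leaves and at least three ends. A \emph{region} is a branching product that is maximal under inclusion.
\end{definition}

A tuple $\mathbf A=(A_1,\dots,A_n)$ of disjoint nonempty subsets of $V$ is \emph{admissible} if every $\Gamma[A_i]$ is connected, has minimum degree at least two, and is not a cycle. We identify a coloring with its tuple of color classes. A tuple of disjoint ample sets is admissible.

For admissible $\mathbf A$, the subcomplex
\[\Gamma[\mathbf A]=\Gamma[A_1]\times\dots\times\Gamma[A_n]\subseteq D\]
is locally convex. It is the ordered form of a legal-pair subcomplex of An, Oh and Park \cite[Lemma~3.5]{AOP26}. A \emph{lift} of $\mathbf A$ is a component of $p^{-1}(\Gamma[\mathbf A])$. By local convexity, a lift is a copy of the product of the universal covers of the graphs $\Gamma[A_i]$. Its edges in the $i$-th direction have type $i$, so it is a branching product.

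\begin{lemma}[Classification of regions]\label{Lem:Regions}
Every branching product lies in a region. The regions are exactly the lifts of admissible colorings.
\end{lemma}
\begin{proof}
Let $S=\prod S_i$ be a branching product. On $S$ the map $p_i$ depends only on the $i$-th coordinate, and it immerses $S_i$ in $\Gamma$. The images $p_i(S_i)$ are pairwise disjoint. Each is a connected subgraph of $\Gamma$ with no leaves and with a vertex of degree at least three. Their vertex sets thus form an admissible tuple, one of whose lifts contains $S$.

Order the admissible tuples by coordinatewise inclusion. A given lift of $\mathbf A$ lies in some lift of $\mathbf B$ if and only if $\mathbf A\subseteq\mathbf B$. Hence every branching product lies in a lift of a maximal admissible tuple, and these lifts are the regions.

Admissible colorings are clearly maximal. Conversely, let $\mathbf A$ be admissible and suppose that $U=V\setminus\bigcup A_i$ is nonempty. If a vertex of $U$ has two neighbors in some $A_i$, it can be added to $A_i$. Otherwise $\Gamma[U]$ has minimum degree at least $(2n+3)-n\geq2$. Since $\Gamma$ is connected, any component of $\Gamma[U]$ is adjacent to some $A_i$ and can be added to it. In both cases $\mathbf A$ is not maximal.
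\end{proof}

\subsection{Invariance under quasi-isometries}

\begin{proposition}[Invariance of regions]\label{Prop:Invariance}
Let $f\colon X\to X'$ be a quasi-isometry, and let $C$ be as in Theorem~\ref{Thm:Huang}. For a region $R$, let $f_*R$ be the union of the flats $f_*F$ with $F\subseteq R$. Then $f_*R$ is a region at Hausdorff distance at most $C$ from $f(R)$. The map $f_*$ is a bijection between the sets of regions, with inverse $\bar f_*$. If two regions share a flat, then so do their images.
\end{proposition}
\begin{proof}
For a flat $F=\prod\ell_i$, put $\partial F=\prod\partial\ell_i\subseteq\prod\partial\cT_i$, and call the $2^n$ elements of this set the \emph{corners} of $F$.

Consider finitely many flats. For all large $r$, the intersection of their $r$-neighborhoods is at finite Hausdorff distance from a product $\prod J_i$. Here $J_i$ is a point, a ray or a line, according as the $i$-th lines of the flats have $0$, $1$ or $2$ ends in common. This product has asymptotic dimension $n$ exactly when the flats have a common corner. Consequently,
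\begin{equation}\label{Eq:Corners}
\partial F_1\cap\dots\cap\partial F_k\neq\varnothing\quad\Longleftrightarrow\quad\partial f_*F_1\cap\dots\cap\partial f_*F_k\neq\varnothing.
\end{equation}

Write $R=\prod S_i$ and $Z=\prod\partial S_i$. Given $\xi\in Z$, consider all flats of $R$ with corner $\xi$. By \eqref{Eq:Corners} and the finiteness of corner sets, their images have a common corner. Choose one and call it $\varphi(\xi)$.

The map $\varphi$ is injective. Indeed, suppose that $\xi_i\neq\zeta_i$, and let $\omega$ be a third end of $S_i$. Take two flats of $R$ with corner $\xi$ whose $i$-th lines are $(\xi_i,\zeta_i)$ and $(\xi_i,\omega)$. Take a third with corner $\zeta$ whose $i$-th line is $(\zeta_i,\omega)$. These three flats have no common corner, so $\varphi(\xi)\neq\varphi(\zeta)$ by \eqref{Eq:Corners}. Comparing cardinalities, we obtain
\begin{equation}\label{Eq:Boxes}
\varphi(\partial F)=\partial f_*F\qquad\text{for every flat }F\subseteq R.
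\end{equation}

Join two tuples of ends by an edge of \emph{direction} $i$ if they differ exactly in the $i$-th coordinate. If $\xi,\zeta\in Z$ are joined, then $\{\xi,\zeta\}=\partial F_1\cap\partial F_2$ for suitable flats of $R$, since every factor has at least three ends. By \eqref{Eq:Boxes}, $\{\varphi(\xi),\varphi(\zeta)\}$ is then a product set with two elements. Thus $\varphi$ sends edges to edges, and it restricts to an isomorphism of cube graphs on each $\partial F$.

Two edges of the same direction at a common vertex lie in a triangle, so their images have the same direction. Two edges of different directions at a common vertex span a square in some $\partial F$. Their images therefore have different directions, and opposite sides of this square have images of the same direction. It follows that there is a permutation $\sigma$ such that $\varphi$ sends all edges of direction $i$ to edges of direction $\sigma(i)$. Hence the $\sigma(i)$-th coordinate of $\varphi(\xi)$ depends only on $\xi_i$, and it does so injectively.

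We conclude that $\varphi(Z)=\prod Z'_j$, where each $Z'_j\subseteq\partial\cT'_j$ has at least three elements. Let $S'_j$ be the union of the lines with both ends in $Z'_j$. By \eqref{Eq:Boxes}, the products of such lines are exactly the flats $f_*F$ with $F\subseteq R$. So $f_*R=\prod S'_j$ is a branching product. The distance bound holds because $R$ is the union of its flats.

Finally, let $R'$ be a region containing $f_*R$. Then $\bar f_*R'$ is a branching product containing $R$, so it equals $R$. Every flat of $R'$ is therefore the image of a flat of $R$, and $R'=f_*R$. The remaining assertions follow.
\end{proof}

\section{The move graph}\label{Sec:Moves}

\begin{definition}[Stations and moves]
A \emph{station} is a point $x\in X$ with $p(x)\in V^n$. A \emph{move} at $x$ is the lift, starting at $x$, of a path in which one particle crosses an edge of $\Gamma$ to an unoccupied vertex while the others stay fixed. That vertex is the \emph{target} of the move. The \emph{move graph} $\cG$ has the stations as its vertices and the moves, up to reversal, as its edges.
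\end{definition}

The stations are coarsely dense in $X$. A move at $x$ is determined by its particle and its target.

\subsection{Connectedness}

A path in $X$ may crowd several particles onto one edge of $\Gamma$. We show that this can be avoided, using the states that underlie \'Swi\k{a}tkowski's model of the configuration space \cite{Swi01}.

\begin{proposition}\label{Prop:Connected}
The move graph is connected.
\end{proposition}
\begin{proof}
Stratify $\Conf_n(\Gamma)$ by recording the vertex or open edge of $\Gamma$ that contains each particle, together with the order of the particles on each open edge. Every stratum is a product of open simplices. A \emph{state} is a lift of a stratum to the universal cover of $\Conf_n(\Gamma)$. Its \emph{level} is the number of particles in open edges. We use two operations on states.
\begin{itemize}
\item A \emph{descent} takes a particle from an open edge to an unoccupied endpoint of that edge, without passing another particle. It lowers the level by one.
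\item A \emph{slide} takes a particle from a vertex to an unoccupied neighbor, across an edge with no particle in its interior. It preserves the level.
\end{itemize}
Two operations that involve different particles and disjoint sets of vertices can be performed simultaneously, so they commute.

Let $\cL_k$ be the graph whose vertices are the states of level at most $k$ and whose edges are the descents and slides between them. Every state contains a vertex of $X$, and every edge of $X$ either stays in one state or realizes a descent or its reverse. Hence $\cL_n$ is connected. Since $\cL_0=\cG$, it suffices to prove that $\cL_{k-1}$ is connected whenever $k\geq1$ and $\cL_k$ is connected. We will assign to each state $s$ of level $k$ a component $K(s)$ of $\cL_{k-1}$, so that every descent from $s$ ends in $K(s)$ and slides do not change $K(s)$. This proves the implication.

Call a vertex of $\Gamma$ \emph{marked} in $s$ if it is an endpoint of an open edge containing a particle. Slides preserve the marked vertices, and there is a descent to every unoccupied marked vertex. A \emph{push} is a slide from a marked vertex to an unmarked one. At most $2n$ vertices are marked or occupied, so there are at least three pushes from each occupied marked vertex.

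\smallskip
\noindent\emph{Step 1: all descents from $s$ end in one component.}
Consider two descents to different vertices. If they move different particles, they commute. If they move the same particle, then it is alone on its edge, and the two results differ by a slide. In both cases the results are connected in $\cL_{k-1}$.

Now consider two descents to the same vertex $u$, and let $v\neq u$ be another marked vertex. If $v$ is unoccupied, compare both with a descent to $v$. If $v$ is occupied, first apply a push from $v$. It commutes with both descents, so it does not change the components in which they end.

This defines $K(s)$ whenever $s$ has an unoccupied marked vertex. Commuting a slide with a descent gives the following rule.
\begin{itemize}
\item[$(*)$] If $s$ and $s'$ differ by a slide and some marked vertex is unoccupied in both, then $K(s)=K(s')$.
\end{itemize}

\smallskip
\noindent\emph{Step 2: states without descents.}
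If all marked vertices of $s$ are occupied, put $K(s)=K(s^+)$, where $s^+$ is the result of any push. Two pushes with different sources and different targets commute, and so they give the same value by two applications of $(*)$. There are at least two sources, each with at least three targets, so any two pushes are connected by a chain of such pairs. Thus $K(s)$ is well defined.

Now $K$ is invariant under every push. This holds by definition if all marked vertices are occupied, and by $(*)$ otherwise.

\smallskip
\noindent\emph{Step 3: invariance under slides.}
Let a slide across the edge $vw$ take $s$ to $s'$. Some other edge contains a particle in its interior, so there is a marked vertex $u\notin\{v,w\}$. If $u$ is unoccupied, apply $(*)$. Otherwise choose a push from $u$ whose target is not in $\{v,w\}$. It commutes with the slide, and $(*)$ applies to the pushed states. Hence $K(s)=K(s')$.
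\end{proof}

\subsection{Local structure}

\begin{lemma}[Particles and targets]\label{Lem:Local}
Two distinct moves at a station lie in a common $4$-cycle of $\cG$ if and only if they have different particles and different targets. The cycle is then obtained by performing the two moves in both orders.

Moreover, let $\psi\colon\cG\to\cG'$ be an isomorphism. After a renumbering of the particles of $X'$, it sends moves of particle $i$ to moves of particle $i$. It sends two moves at a station with the same target to two moves with the same target.
\end{lemma}
\begin{proof}
Since $X$ is simply connected, each $p_i$ maps a $4$-cycle of $\cG$ to a null-homotopic closed edge path in $\Gamma$. Such a path has even length, and it backtracks unless it is constant. The $4$-cycle does not backtrack. It therefore moves two particles alternately, each across an edge and back, and these two edges are disjoint. The converse is clear.

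Say that two moves at $x$ \emph{conflict} if they have the same particle or the same target. By the first assertion, $\psi$ preserves this relation. Pairwise conflicting moves all have the same particle or all have the same target. At most $n$ moves have a given target, while each particle has at least $(2n+3)-(n-1)>n$ moves. Thus two moves have the same particle exactly when they belong to a set of more than $n$ pairwise conflicting moves. Two distinct moves have the same target exactly when they conflict and have different particles. So $\psi$ preserves both relations, and it induces a permutation $\sigma_x$ of the particles at each station $x$.

Let a move of particle $i$ join $x$ to $y$. Clearly $\sigma_x(i)=\sigma_y(i)$. For $j\neq i$, this move spans a $4$-cycle with some move of particle $j$, which gives $\sigma_x(j)=\sigma_y(j)$. By Proposition~\ref{Prop:Connected}, $\sigma_x$ does not depend on $x$.
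\end{proof}

\subsection{Regions through a station}

For a station $x$, let $\cR(x)$ be the set of regions containing $x$. Let $\Omega(x)$ be the set of colorings with $c(p_i(x))=i$ for all $i$. It has cardinality
\[M=n^{N-n}.\]
For admissible $c\in\Omega(x)$, let $R_c$ be the lift of $c$ through $x$. By Lemma~\ref{Lem:Regions}, $c\mapsto R_c$ is a bijection from the admissible colorings in $\Omega(x)$ onto $\cR(x)$. We call a region \emph{ample} if its coloring is ample.

\begin{lemma}[Upper bounds]\label{Lem:Upper}
Let $x$ and $y$ be distinct stations.
\begin{enumerate}
\item We have $|\cR(x)|\leq M$ and $|\cR(x)\cap\cR(y)|\leq M/n$.
\item If $x$ and $y$ are not adjacent in $\cG$, then $|\cR(x)\cap\cR(y)|\leq M/n^2$.
\item Every subset of $\cR(x)$ with more than $M/2$ elements contains regions $R,R^+$ such that
\[d(z,x)\leq d(z,R)+d(z,R^+)\qquad\text{for all }z\in X.\]
In particular, $R\cap R^+=\{x\}$.
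\end{enumerate}
\end{lemma}
\begin{proof}
The bound $|\cR(x)|\leq M$ is clear. Suppose that some region contains $x$ and $y$. Every such region contains the product of the segments $[x_i,y_i]\subseteq\cT_i$. This product projects to $n$ disjoint non-backtracking edge paths in $\Gamma$, the $i$-th starting at $p_i(x)$. The coloring of the region must equal $i$ along the $i$-th path.

As $x\neq y$, the paths visit at least one vertex that is unoccupied at $x$. If $x$ and $y$ are not adjacent, then the paths have total length at least two. Since $\Gamma$ is simple, they then visit at least two such vertices. This proves (1) and (2).

For $c\in\Omega(x)$, define $c^+\in\Omega(x)$ by adding $1$ modulo $n$ to the color of each unoccupied vertex. This is a permutation of $\Omega(x)$, so the subset in (3) contains both $R=R_c$ and $R^+=R_{c^+}$ for some $c$. Write $R=\prod S_i$ and $R^+=\prod S_i^+$. The intersection $R\cap R^+$ is a product of subtrees and projects into $\Gamma[c]\cap\Gamma[c^+]=\{p(x)\}$. Hence $S_i\cap S_i^+=\{x_i\}$ for all $i$. For any $z_i\in\cT_i$, the point $x_i$ is then the closest point to $z_i$ in at least one of $S_i$ and $S_i^+$. Summing over $i$ proves (3).
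\end{proof}

\begin{lemma}[Lower bounds]\label{Lem:Lower}
Suppose that $\Gamma$ is $n$-robust, and let $x$ be a station.
\begin{enumerate}
\item At least $(1-\eta)M^2$ pairs $(c,c^*)\in\Omega(x)^2$ are linked. For each of them, $R_c\cap R_{c^*}$ contains a lift of a tuple of ample sets, and hence contains a flat.
\item At least $(1-\eta)M$ ample regions contain $x$. If $y$ is adjacent to $x$, then at least $(1-\eta)M/n$ ample regions contain both $x$ and $y$.
\end{enumerate}
\end{lemma}
\begin{proof}
The counts at $x$ follow from Lemma~\ref{Lem:Sampling}(2), with $W$ the set of occupied vertices. For linked $c,c^*$, the lift through $x$ of the tuple $(c^{-1}(i)\cap(c^*)^{-1}(i))_i$ lies in both regions.

If $y$ is obtained by moving particle $i$ to $w$, then $y\in R_c$ for every admissible $c\in\Omega(x)$ with $c(w)=i$. Apply Lemma~\ref{Lem:Sampling}(2) again, with $w$ added to $W$.
\end{proof}

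\section{Rigidity of quasi-isometries}\label{Sec:Rigidity}

In this section $\Gamma$ and $\Gamma'$ are $n$-robust. We first replace a quasi-isometry by an isomorphism of move graphs, and then show that every such isomorphism is standard.

\subsection{Recovering the stations}

We need a simple form of the fractional Helly theorem for subtrees; see \cite{AK79,GHS02} for sharper statements.

\begin{lemma}[Fractional Helly property]\label{Lem:Helly}
Let $0<\lambda<1/2$, and let $S_1,\dots,S_M$ be subtrees of a tree, some of which may be empty. Suppose that $S_a\cap S_b\neq\varnothing$ for at least $(1-\lambda^2)M^2$ ordered pairs $(a,b)$. Then some vertex lies in $S_a$ for at least $(1-2\lambda)M$ indices $a$.
\end{lemma}
\begin{proof}
Call $a$ \emph{good} if $S_a$ meets $S_b$ for at least $(1-\lambda)M$ indices $b$. At most $\lambda M$ indices are not good. Root the tree, and for good $a$ let $t_a$ be the vertex of $S_a$ closest to the root. Choose a good $a$ with $t_a$ farthest from the root. If $b$ is good and $z\in S_a\cap S_b$, then $t_a\in[t_b,z]\subseteq S_b$. There are at least $(1-2\lambda)M$ such indices $b$.
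\end{proof}

\begin{proposition}[Quasi-isometries preserve the move graph]\label{Prop:Stations}
Let $f\colon X\to X'$ be a quasi-isometry. Then $N=N'$, and there is an isomorphism $\psi\colon\cG\to\cG'$ such that $d(f(x),\psi(x))$ is bounded in terms of $X$, $X'$ and the quasi-isometry constants.
\end{proposition}
\begin{proof}
Put $\lambda=\sqrt\eta=1/(10n^2)$ and $\theta=2n\lambda=1/(5n)$. Fix a station $x\in X$. For admissible $c\in\Omega(x)$, write $f_*R_c=\prod_jS'_{c,j}$. For the other $c\in\Omega(x)$, put $S'_{c,j}=\varnothing$.

If $c$ and $c^*$ are linked, then $f_*R_c$ and $f_*R_{c^*}$ share a flat, by Lemma~\ref{Lem:Lower} and Proposition~\ref{Prop:Invariance}. So Lemma~\ref{Lem:Helly} applies to the family $(S'_{c,j})_{c\in\Omega(x)}$ for each $j$, and gives a vertex $t_j\in\cT'_j$. The point $t=(t_1,\dots,t_n)$ lies in at least $(1-\theta)M$ of the regions $f_*R_c$. In particular, $t\in X'$.

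If some particles of $t$ lie in open edges of $\Gamma'$, then every region containing $t$ contains the lifts through $t$ of these entire edges. Taking each such particle to an endpoint, we obtain a station $x'$ lying in every region that contains $t$. Thus
\begin{equation}\label{Eq:Match}
|f_*\cR(x)\cap\cR(x')|\geq(1-\theta)M.
\end{equation}
By Lemma~\ref{Lem:Upper}(1), $M'\geq(1-\theta)M>M/n$. Both $M$ and $M'$ are powers of $n$, so $M'\geq M$. The same argument for $\bar f$ gives $M=M'$, and hence $N=N'$.

Suppose that two stations $x'$ and $x''$ satisfy \eqref{Eq:Match} for the same $x$. Since $|\cR(x)|\leq M$, they lie in at least $(1-2\theta)M>M/n$ common regions, so $x'=x''$. We may therefore define $\psi(x)=x'$. Because $M=M'$ and $\bar f_*=f_*^{-1}$, condition \eqref{Eq:Match} is symmetric in the two spaces. Hence the map constructed from $\bar f$ is inverse to $\psi$.

Let $x$ and $y$ be adjacent. At most $\theta M$ regions of $\cR(x)$ have images that miss $\psi(x)$, and likewise for $y$. Lemma~\ref{Lem:Lower}(2) gives
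\[|\cR(\psi(x))\cap\cR(\psi(y))|\geq\frac{(1-\eta)M}{n}-2\theta M=\Bigl(\frac35-\eta\Bigr)\frac Mn>\frac M{n^2}.\]
By Lemma~\ref{Lem:Upper}(2), $\psi(x)$ and $\psi(y)$ are adjacent. The same holds for $\psi^{-1}$, so $\psi$ is an isomorphism.

Finally, apply Lemma~\ref{Lem:Upper}(3) to the regions of $\cR(x)$ whose images contain $\psi(x)$. By Proposition~\ref{Prop:Invariance}, the point $\bar f(\psi(x))$ is uniformly close to both of the resulting regions $R$ and $R^+$. It is therefore uniformly close to $x$, and the distance bound follows.
\end{proof}

\subsection{Recovering the graph}

\begin{proposition}[Isomorphisms of move graphs]\label{Prop:Standard}
Every isomorphism $\psi\colon\cG\to\cG'$ is the restriction of a standard isomorphism.
\end{proposition}
\begin{proof}
Renumber the particles as in Lemma~\ref{Lem:Local}. Say that $w\in V$ is \emph{visible} at a station $x$ if it is occupied or is the target of a move at $x$. For such $w$, define $\alpha_x(w)\in V'$ as follows. If particle $i$ occupies $w$, put $\alpha_x(w)=p'_i(\psi(x))$. Otherwise choose a move at $x$ with target $w$, and let $\alpha_x(w)$ be the target of its image. By Lemma~\ref{Lem:Local}, the choice does not matter.

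Suppose that a move joins $x$ to $y$. Then $\alpha_x(w)=\alpha_y(w)$ in each of the following cases:
\begin{enumerate}
\item[(a)] the moving particle enters or leaves $w$;
\item[(b)] a stationary particle occupies $w$;
\item[(c)] a stationary particle is adjacent to $w$, and $w$ is unoccupied at both $x$ and $y$.
\end{enumerate}
Cases (a) and (b) are immediate. In case (c), the two moves of that particle to $w$, at $x$ and at $y$, are opposite sides of a $4$-cycle. So are their images, which therefore have the same target.

\smallskip
\noindent\emph{Step 1: a map for each ample region.}
Let $R$ be an ample region with color classes $A_1,\dots,A_n$, and let $w\in A_i$. We claim that $\alpha_x(w)$ is the same for all stations $x\in R$ at which $w$ is visible.

If $w$ is unoccupied at $x$, take particle $i$ to $w$ along a shortest path in $\Gamma[A_i]$. Either this is a single move, or some other particle is adjacent to $w$ throughout. By (a) and (c), the value does not change.

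It remains to compare two stations $x,y\in R$ at which particle $i$ occupies $w$. By (b), we may change the other coordinates freely within $R$. Choose $j\neq i$. As $A_j$ is ample, we can arrange that $x$ and $y$ agree outside the $i$-th coordinate and that particle $j$ is adjacent to $w$. Now move particle $i$ along $[x_i,y_i]$. Each move falls under (a) or (c), which proves the claim.

Denote the common value by $\alpha_R(w)$. This defines a map $\alpha_R\colon V\to V'$.

\smallskip
\noindent\emph{Step 2: a single map.}
Let $c,c^*\in\Omega(x)$ be linked. By Lemma~\ref{Lem:Lower}(1), $R_c\cap R_{c^*}$ contains a lift of a tuple of ample sets. Every $w\in V$ is visible at some station of this lift, since particle $1$ can be placed at a neighbor of $w$. Hence $\alpha_{R_c}=\alpha_{R_{c^*}}$.

By averaging, some $c$ is linked to at least $(1-\eta)M$ colorings in $\Omega(x)$. So there is a map $\alpha^x\colon V\to V'$ that equals $\alpha_R$ for all but at most $\eta M$ of the ample regions $R\in\cR(x)$. Adjacent stations $x,y$ lie in at least $(1-\eta)M/n>2\eta M$ common ample regions, so $\alpha^x=\alpha^y$. By Proposition~\ref{Prop:Connected}, all these maps are equal to one map $\alpha$. Occupied vertices are visible, so
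\begin{equation}\label{Eq:Descends}
p'_i(\psi(x))=\alpha(p_i(x))\qquad\text{for every station $x$ and every $i\in[n]$.}
\end{equation}

\smallskip
\noindent\emph{Step 3: conclusion.}
Any two vertices of $\Gamma$ are occupied simultaneously at some station, so $\alpha$ is injective by \eqref{Eq:Descends}. In both graphs, every vertex is occupied at some station and every edge is crossed by some move. Since $\psi$ is an isomorphism, \eqref{Eq:Descends} shows that $\alpha$ is a graph isomorphism.

Lift the induced isomorphism $D\to D'$ to a standard isomorphism $\Psi$ that agrees with $\psi$ at one station. The images of any move under $\Psi$ and $\psi$ have the same projection to $D'$. Since $\cG$ is connected, uniqueness of path lifting gives $\Psi=\psi$ on $\cG$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
By Propositions~\ref{Prop:Stations} and~\ref{Prop:Standard}, $f$ is uniformly close to a standard isomorphism on the stations. The stations are coarsely dense, so the same holds on all of $X$.

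For uniqueness, let $\Psi$ be a standard automorphism at bounded distance from the identity. It preserves every flat, and hence every region. By Lemmas~\ref{Lem:Lower}(2) and~\ref{Lem:Upper}(3), each station is the intersection of two regions, so $\Psi$ fixes all stations. Its image in $\Aut(\Gamma)\times\Sym_n$ therefore acts trivially on $D\cap V^n$ and is trivial. Thus $\Psi$ is a deck transformation with a fixed point, and so it is the identity.
\end{proof}

\section{Applications to graph braid groups}\label{Sec:Applications}

\subsection{Classification and rigidity}

\begin{proof}[Proof of Corollary~\ref{Cor:Classification}]
If $\Gamma$ is $n$-robust, then $X_n(\Gamma)$ contains a flat by Lemma~\ref{Lem:Lower}. It also embeds isometrically in a product of $n$ trees. Its asymptotic dimension is therefore $n$. Hence a quasi-isometry between the two groups forces $n=m$, and Theorem~\ref{Thm:Main} gives $\Gamma\cong\Gamma'$. The converse is clear.
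\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Groups}]
The deduction is the usual one; compare \cite{Sch95}. Theorem~\ref{Thm:Main} says that $\EB_n(\Gamma)\to\QI(\B_n(\Gamma))$ is an isomorphism.

Let $\phi\colon H_1\to H_2$ be an isomorphism between finite-index subgroups of $\EB_n(\Gamma)$. It induces a quasi-isometry $f$ of $X$ such that $fh$ and $\phi(h)f$ are at bounded distance for each $h\in H_1$. Let $\Psi$ be the standard automorphism close to $f$. By uniqueness, $\phi(h)=\Psi h\Psi^{-1}$ for all $h\in H_1$. An element of $\EB_n(\Gamma)$ that centralizes a finite-index subgroup has bounded displacement, and so it is trivial. This identifies the commensurator. Since $\B_n(\Gamma)$ and $\PB_n(\Gamma)$ are normal in $\EB_n(\Gamma)$, it also identifies their automorphism groups, proving (1).

Let $H$ be a finitely generated group quasi-isometric to $X$. Left multiplication gives a proper cobounded quasi-action of $H$ on $X$ with uniform constants. By Theorem~\ref{Thm:Main}, each element acts at uniformly bounded distance from a unique element of $\EB_n(\Gamma)$. This defines a homomorphism $H\to\EB_n(\Gamma)$, and the resulting isometric action is again proper and cobounded. So the kernel is finite and the image has finite index. The converse in (2) is clear.
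\end{proof}

\subsection{Random graphs and prescribed symmetry}

\begin{proof}[Proof of Corollary~\ref{Cor:Random}]
We use the following facts from \cite[Chapters~7 and~9]{Bol01}. If $C_n$ is large and $q$ is in the stated range, then with probability tending to $1$ the connectivity of $G(N,q)$ equals its minimum degree, and its automorphism group is trivial. The number of isomorphism classes of graphs on $N$ vertices is $(1+o(1))2^{\binom N2}/N!$.

By Chernoff's inequality, the minimum degree of $G(N,q)$ is at least $Nq/2$ with probability tending to $1$. Taking $C_n\geq2c_n$, we obtain the first assertion from Proposition~\ref{Prop:Robust} and Corollary~\ref{Cor:Groups}.

For $q=1/2$, this shows that $(1-o(1))2^{\binom N2}$ labeled graphs are $n$-robust. They form at least $(1-o(1))2^{\binom N2}/N!$ isomorphism classes. By Corollary~\ref{Cor:Classification}, different classes give braid groups that are not quasi-isometric.
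\end{proof}

\begin{corollary}[Prescribed symmetry]
Let $n\geq2$, and let $Q$ be a finite group. There are infinitely many pairwise non-quasi-isometric graph $n$-braid groups $G$ such that $G$ is normal in $\QI(G)$ and $\QI(G)/G\cong\Out(G)\cong Q$.
\end{corollary}
\begin{proof}
There are infinitely many cubic graphs with automorphism group $Q$ \cite{Sab57}. The complement of such a graph has the same automorphism group, and any two of its $N$ vertices have at least $N-8$ common neighbors. For large $N$ it is $n$-robust by Example~\ref{Ex:Dense}. Now apply Corollaries~\ref{Cor:Classification} and~\ref{Cor:Groups}.
\end{proof}

\end{document}
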